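\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\G}{\mathsf{G}}
\newcommand{\Ps}{\mathsf{P}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\opp}{\mathrm{i}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\interior}{int}

\begin{document}

\title[Counting and PS-measures beyond Borel Anosov groups]{Orbital counting and Patterson--Sullivan measures beyond Borel Anosov groups}
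\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the orbital counting theorem for Borel Anosov groups is false for general Anosov groups. There are Zariski dense projective Anosov subgroups of $\SL(d,\Z)$ whose orbit in the symmetric space has $\exp(\delta T-\Theta(T^{1/3}))$ points in the ball of radius $T$. In similar examples the direction of maximal growth is interior to the limit cone, yet the growth indicator is neither differentiable nor strictly concave there, and the Patterson--Sullivan measure is not unique. We also show that the Riemannian critical exponent is discontinuous among Zariski dense Anosov representations.

In the positive direction, we prove differentiability, divergence, uniqueness and double ergodicity in every interior direction for Zariski dense groups that are Anosov with respect to all simple roots but one. This settles these questions for Anosov groups in rank two. All four conclusions can fail when two roots are omitted.
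\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\G$ be the identity component of a semisimple real algebraic group without compact factors. Fix a Cartan decomposition $\G=\mathsf K\exp(\fa^+)\mathsf K$, with simple roots $\Delta$, Cartan projection $\kappa$ and opposition involution $\opp$. The Riemannian distance from $o=\mathsf K$ to $go$ in $\G/\mathsf K$ is $\norm{\kappa(g)}$. We write $\Fc$ for the Furstenberg boundary, $\Fc^{(2)}$ for the set of transverse pairs, and $B:\G\times\Fc\to\fa$ for the Iwasawa cocycle.

For a Zariski dense discrete subgroup $\Ga<\G$, put
$$
N_\Ga(T)=\#\{\ga\in\Ga:\norm{\kappa(\ga)}\le T\},\qquad \delta(\Ga)=\limsup_{T\to\infty}\frac1T\log N_\Ga(T).
$$
Quint's growth indicator $\psi_\Ga$ records the growth rate in each direction of the limit cone $\Lc(\Ga)$. Its maximum on the unit sphere is $\delta(\Ga)$, attained at a single vector $u_\Ga$, the \emph{direction of maximal growth}. A form $\phi\in\fa^*$ is \emph{tangent at $v$} if $\phi\ge\psi_\Ga$ and $\phi(v)=\psi_\Ga(v)$.

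\begin{definition}
A probability measure $\nu$ on $\Fc$ is a \emph{$\phi$-Patterson--Sullivan measure} (PS-measure) for $\Ga$ if $\nu(\ga E)=\int_Ee^{-\phi B(\ga,x)}\,d\nu(x)$ for all $\ga\in\Ga$ and all Borel sets $E$.
\end{definition}

For Zariski dense Borel Anosov groups these objects are well understood. One has $N_\Ga(T)\sim ce^{\delta(\Ga)T}$ \cite{Sam,ELO1}. The vector $u_\Ga$ lies in $\interior\Lc(\Ga)$, where $\psi_\Ga$ is analytic and strictly concave \cite{Sam,PS}. Each tangent form has a divergent Poincar\'e series, a unique PS-measure, and an ergodic Bowen--Margulis--Sullivan measure \cite{LO}.

For a $\Ps_\theta$-Anosov group with $\theta\neq\Delta$, the analogous statements are known after projecting $\kappa$ to the partial Cartan subspace $\fa_\theta$. See \cite{Sam2,CZZ,KOW}, the counting theorem of Edwards--Lee--Oh \cite{ELO2}, and \cite{KOZ,RW} for relatively Anosov groups. Kim--Zimmer \cite{KZ} lifted the measure theory to $\Fc$ for forms $\phi\in\fa_\theta^*$, the span of the fundamental weights $\{\omega_\alpha\}_{\alpha\in\theta}$. The Riemannian distance, however, involves all of $\kappa$. This paper asks whether the Borel Anosov theory holds for the full Cartan projection of an Anosov group. The general answer is no, but much of the theory survives when only one root is missing from $\theta$.

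\subsection{Orbital counting}
In $\SL(d,\R)$ we use the standard simple roots $\alpha_1,\dots,\alpha_{d-1}$, so $\Ps_1$-Anosov means projective Anosov.

\begin{theorem}[Failure of purely exponential growth]\label{thm:count}
For every $d\ge26$ there are a Zariski dense, free, $\Ps_1$-Anosov group $\Ga<\SL(d,\Z)$ and constants $0<c<C$ such that, for all large $T$,
$$
e^{\delta(\Ga)T-CT^{1/3}}\le N_\Ga(T)\le e^{\delta(\Ga)T-cT^{1/3}}.
$$
Moreover, $u_\Ga$ lies in a wall of $\fa^+$.
\end{theorem}

Thus $N_\Ga(T)$ is not comparable to $T^ke^{\delta(\Ga)T}$ for any $k\in\R$, and the Riemannian Poincar\'e series converges at its critical exponent.

\subsection{Growth indicators and PS-measures}
Assuming that $u_\Ga$ is regular does not restore the theory.

\begin{theorem}[Failure in an interior direction]\label{thm:regular}
For every $d\ge16$ there is a Zariski dense, free, $\Ps_1$-Anosov group $\Ga<\SL(d,\Z)$ with $u_\Ga\in\interior\Lc(\Ga)$ such that the following hold for the tangent form $\phi=\delta(\Ga)\langle u_\Ga,\cdot\rangle$.
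\begin{enumerate}
\item $\sum_{\ga}e^{-\delta(\Ga)\norm{\kappa(\ga)}}\le\sum_\ga e^{-\phi\kappa(\ga)}<\infty$.
\item $\psi_\Ga$ is not differentiable at $u_\Ga$, and it is linear on a two-dimensional sector through $u_\Ga$.
\item The limit set in $\Fc$ carries mutually singular $\phi$-PS-measures $\nu_1,\nu_2$, and $\Ga$ is not ergodic on $(\Fc^{(2)},\nu_1\otimes\nu_1)$.
\end{enumerate}
\end{theorem}

\subsection{Variation of the critical exponent}
Critical exponents of forms in $\fa_\theta^*$ depend analytically on a $\Ps_\theta$-Anosov representation \cite{BCLS,PS}. Dey--Oh \cite{DO} prove continuity results for the projected growth indicator, and discuss examples in which the limit cone jumps. We show that $\delta$ itself jumps.

\begin{theorem}[Discontinuity]\label{thm:jump}
For every $d\ge10$ there are Zariski dense $\Ps_1$-Anosov representations $\rho_k\to\rho$ of a free group into $\SL(d,\R)$, with $\rho$ also Zariski dense and $\Ps_1$-Anosov, such that $\inf_k\delta(\operatorname{im}\rho_k)>\delta(\operatorname{im}\rho)$.
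\end{theorem}

\subsection{The number of missing roots}
A $\Ps_\theta$-Anosov group is $\Ps_{\theta\cup\opp\theta}$-Anosov, so we may take $\theta$ symmetric.

\begin{theorem}[One missing root]\label{thm:one}
Let $\Ga<\G$ be Zariski dense and $\Ps_\theta$-Anosov, where $\theta=\opp\theta$ omits exactly one simple root. Let $v\in\interior\Lc(\Ga)$. Then $\psi_\Ga$ is differentiable at $v$, and the tangent form $\phi$ at $v$ has the following properties.
\begin{enumerate}
\item $\sum_\ga e^{-\phi\kappa(\ga)}=\infty$.
\item There is exactly one $\phi$-PS-measure $\nu_\phi$ on $\Fc$. It gives full mass to the contracting conical limit set.
\item $\Ga$ is ergodic on $(\Fc^{(2)},\nu_\phi\otimes\nu_{\phi\circ\opp})$. Equivalently, the Weyl chamber flow is ergodic for the associated Bowen--Margulis--Sullivan measure.
\end{enumerate}
\end{theorem}

Together with the Borel case, this covers every Zariski dense Anosov subgroup of a group of rank two. It also covers Zariski dense projective Anosov subgroups of $\SL(4,\R)$. For $\phi\in\fa_\theta^*$, parts (2) and (3) are due to Kim--Zimmer \cite{KZ}. They also exhibit a form in rank two for which ergodicity fails. By Theorem~\ref{thm:one}, that form is not tangent at any interior direction.

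\begin{theorem}[Two missing roots]\label{thm:two}
Let $\G=\SO_0(2,6)\times\SO_0(2,6)$. There are a Zariski dense $\Ps_\theta$-Anosov group $\Ga<\G$ with $\#(\Delta\smallsetminus\theta)=2$, a vector $v\in\interior\Lc(\Ga)$ and a form tangent at $v$ for which differentiability, divergence, uniqueness and double ergodicity all fail.
\end{theorem}

We do not claim that the dimension bounds above are optimal, or that the examples are stable under deformation. Theorem~\ref{thm:one} makes no assertion about counting asymptotics.

\subsection{Outline of paper}
Part 1 fixes notation, and Part 2 builds the examples. We start from two Anosov free groups, each of whose growth is dominated by a normal subgroup of convergence type with Cartan projections in certain walls. The walls differ for the two groups. In a free product with widely separated factors the Poincar\'e series still converges, and strict convexity of the Euclidean norm places $u_\Ga$ between the growth directions of the two normal subgroups. Part 3 treats one and two missing roots. With one missing root the Levi subgroup has semisimple rank one, and negative curvature lets us cut a regular element into many pieces whose Cartan projections add up.

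The idea of letting a convergent subgroup dominate a free product comes from Dal'bo--Otal--Peign\'e \cite{DOP}, who use cusps in variable negative curvature. Cartwright \cite{Car} found an analogous effect for random walks. The exponent $1/3$ is that of return probabilities on polycyclic groups \cite{Alex}, and our ping-pong estimates follow Benoist \cite{Ben}. Related phase transitions for matrix cocycles are studied in \cite{Rush,MQ}.

\part{Background}

\section{Notation for semisimple groups}\label{sec:notation}

The letters $c,C$ denote positive constants that may change from line to line. We write $|\cdot|$ for word length and $\lambda$ for the Jordan projection. If $g=ke^{\kappa(g)}k'$ and $\kappa(g)$ is regular, then $U(g)\in\Fc$ is the image of the standard flag under $k$. The partial flag $U_\theta(g)$ is defined in the same way.

\subsection{Linear representations}
For $\alpha\in\Delta$ let $\Phi_\alpha$ be a Tits representation \cite[\S3]{KZ}, and scale $\omega_\alpha$ so that $\omega_\alpha\kappa(g)=\log\norm{\Phi_\alpha(g)}$. A flag $x$ determines, up to sign, a unit vector $v_\alpha(x)$ and a unit covector $f_\alpha(x)$. We have $\omega_\alpha B(g,x)=\log\norm{\Phi_\alpha(g)v_\alpha(x)}$, and $x,y$ are transverse exactly when
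$$
\angle(x,y):=\min_{\alpha\in\Delta}|f_\alpha(y)(v_\alpha(x))|>0.
$$
The Cartan decomposition gives
\begin{equation}\label{eq:angle}
\omega_\alpha\kappa(g)+\log\angle(x,U(g^{-1}))\le\omega_\alpha B(g,x)\le\omega_\alpha\kappa(g).
\end{equation}
If $g$ is loxodromic with attracting and repelling flags $g^\pm$, then as $r\to+\infty$,
\begin{equation}\label{eq:lox}
\kappa(g^r)=r\lambda(g)+O(1),\qquad \frac{\Phi_\alpha(g^r)}{\norm{\Phi_\alpha(g^r)}}=\pm v_\alpha(g^+)\otimes f_\alpha(g^-)+o(1).
\end{equation}
For $\SL(d,\R)$ we take $\Phi_p=\wedge^p$, so that $f_p(x)=\,\cdot\wedge v_{d-p}(x)$. The standard inner product on $\fa$ satisfies $\langle H,\cdot\rangle=\sum_p\alpha_p(H)\omega_p$.

\subsection{Zariski dense groups}
Let $\Ga$ be Zariski dense and discrete. We use the following results of Benoist \cite{Ben}. The limit set $\Lambda(\Ga)$ is the unique minimal closed invariant subset of $\Fc$, and it is Zariski dense. The cone $\Lc(\Ga)$ is the closed cone generated by the Jordan projections of loxodromic elements. It is convex with non-empty interior.

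For a unit vector $v$, the value $\psi_\Ga(v)$ is the infimum, over open cones $\mathcal C\ni v$, of the abscissa of convergence of $\sum_{\kappa(\ga)\in\mathcal C}e^{-s\norm{\kappa(\ga)}}$. It is extended homogeneously. In particular, $\sum e^{-\phi\kappa(\ga)}<\infty$ implies $\phi\ge\psi_\Ga$. Quint proved that $\psi_\Ga$ is concave \cite{Q1}, and that every form tangent at a vector of $\interior\fa^+$ has a PS-measure on $\Lambda(\Ga)$ \cite{Q2}.

A finitely generated group is $\Ps_\theta$-Anosov exactly when $\alpha\kappa(\ga)\ge c|\ga|-C$ for all $\alpha\in\theta$ \cite{KLP,BPS}. It is then word hyperbolic, and $U_\theta$ extends continuously to an equivariant embedding $\xi:\partial\Ga\to\G/\Ps_\theta$. For symmetric $\theta$, distinct points have transverse images. The Anosov condition is open.

\part{Construction of the examples}

\section{Weighted words in a free group}\label{sec:words}

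Let $F$ be the free group on $s_1,\dots,s_6$. The infinite reduced words form a mixing subshift of finite type, with shift $S$. Call a map $k$ from $F$ to a finite-dimensional vector space \emph{admissible} if $k(h^{-1})=k(h)$ and there is a H\"older map $\tilde k$ on the subshift with
$$
k(x_1\cdots x_n)=\sum_{j<n}\tilde k(S^jx)+O(1).
$$
For a linear form $\phi$, let $P(\phi)=\lim\frac1n\log\sum_{|h|=n}e^{-\phi k(h)}$. The function $P$ is convex and analytic. Its gradient at $\phi$ is $-m$, where $m=\int\tilde k\,d\mu$ and $\mu$ is the Gibbs measure of $-\phi\tilde k$.

For the rest of the section assume $P(\phi)=0$. Set $w(h)=e^{-\phi k(h)}$, and call $w(E)=\sum_{h\in E}w(h)$ the \emph{weight} of $E\subset F$. We use three standard facts \cite[Chapters 3 and 4]{PP}.
\begin{itemize}
\item[(G1)] The weight $w(h)$ is comparable to the $\mu$-measure of the cylinder of $h$. So spheres have weight $\asymp1$, and $w(hh')\asymp w(h)w(h')$ when $hh'$ is reduced.
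\item[(G2)] If $f$ is H\"older with mean zero, then $\int\max_{l\le n}|\sum_{j<l}f\circ S^j|^2d\mu\le Cn$.
\item[(G3)] If $r\le3$ and $\chi:F\to\Z^r$ records the exponent sums of $s_1,\dots,s_r$, then $w\{|h|=n,\ \chi(h)=q\}\le Cn^{-r/2}$ uniformly in $q$.
\end{itemize}
Fact (G2) is Doob's inequality applied to the martingale part of $f$. Fact (G3) is the local limit bound \cite{GH,AD}. The required aperiodicity is seen on the fixed points $s_1^\infty,\dots,s_r^\infty,s_6^\infty$.

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. We consider two homomorphisms $\pi$ on $F$.
\begin{itemize}
\item[(S)] $\pi:F\to\Z^2\rtimes\SL(2,\Z)<\SL(3,\Z)$ sends $s_1$ to $A$, sends $s_2,s_3,s_4$ to the translation by $e_1$, and kills $s_5,s_6$.
\item[(Z)] $\pi=(\pi_1,\pi_2,\pi_3):F\to\Z^3$ records the exponent sums of $s_1,s_2,s_3$.
\end{itemize}
The \emph{height} of a word is its exponent sum in $s_1$. A word \emph{visits} the heights of its prefixes.

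\begin{lemma}\label{lem:upper}
In case (Z), $\sup_qw(\pi^{-1}(q))<\infty$. In case (S), for each $t>0$ there is $c>0$ with $\sum_hw(h)\norm{\pi(h)}^{-t}e^{c|h|^{1/3}}<\infty$.
\end{lemma}

\begin{proof}
The first assertion follows by summing (G3) over $n$. In case (S), we claim that
\begin{equation}\label{eq:anti}
w\{|h|=n,\ \pi(h)=q\}\le Ce^{-cn^{1/3}}\quad\text{for all }q.
\end{equation}
Put $R=\lceil n^{1/3}\rceil$. If $h$ visits fewer than $R$ heights, each of its consecutive blocks of length $KR^2$ has height in $(-R,R)$. By (G3), such blocks have total weight at most $CK^{-1/2}$. Fix $K$ large. By (G1), the words visiting fewer than $R$ heights then have weight at most $Ce^{-n/KR^2}$.

For each remaining word, the first $R$ heights visited form an interval $I\ni0$. There are $R$ possible intervals. Let $E$ be the set of words of length $n$ with given $I$ and $q$. For $h\in E$ and $J\subset I$ of size $l$, form $h_J$ as follows. Immediately after the first visit to each height in $J$, insert the first of $s_2,s_3,s_4$ that causes no cancellation. Then $\pi(h_J)q^{-1}$ is the translation by $\sum_{j\in J}A^je_1$. This vector determines $J$, because the leading eigenvalue of $A$ exceeds $2$. The insertions do not change heights, so $h_J$ and $J$ determine $h$. Hence $(h,J)\mapsto h_J$ is injective, and (G1) gives
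$$
\binom Rl\,w(E)\le C^{l+1}.
$$
Taking $l=\lfloor R/eC\rfloor$ yields $w(E)\le Ce^{-l}$, which proves \eqref{eq:anti}.

There are $O(M^9)$ elements of $\SL(3,\Z)$ of norm at most $M$. Therefore
$$
\sum_{|h|=n}w(h)\norm{\pi(h)}^{-t}\le CM^9e^{-cn^{1/3}}+CM^{-t}.
$$
Choose $M=e^{cn^{1/3}/10}$.
\end{proof}

\begin{lemma}\label{lem:lower}
In both cases, for each $K$ there is $C$ with the following property. For all integers $R\ge1$ and $1\le M\le KR$, there is a finite set $E\subset\ker\pi\smallsetminus\{e\}$ such that
$$
w(E)\ge e^{-CR}\qquad\text{and}\qquad\norm{k(h)-2MR^2m}\le CR^2\quad\text{for all }h\in E.
$$
\end{lemma}

\begin{proof}
The height has $\mu$-mean zero, by the ergodic theorem, (G1) and the symmetry $w(h^{-1})=w(h)$. Let $\mathcal B$ be the set of words of length $R^2$ that satisfy $\norm{k(h)-R^2m}\le C_1R$ and visit at most $C_1R$ heights. By (G2), $w(\mathcal B)\ge c$ if $C_1$ is large. The set $\mathcal B$ is invariant under inversion. So its words of non-negative height have weight at least $c/2$, and so do its words of non-positive height.

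Concatenate $M$ words of $\mathcal B$, separating them by letters from $\{s_5^{\pm1},s_6^{\pm1}\}$ chosen to prevent cancellation. Use a word of non-positive height when the current height is positive, and a word of non-negative height otherwise. The resulting words have total weight at least $e^{-CR}$. They visit only heights in $[-2C_1R,2C_1R]$, and they satisfy $k(h)=MR^2m+O(R^2)$. Their lengths are $O(R^3)$, so $\pi$ takes at most $e^{CR}$ values on them. By the Cauchy--Schwarz inequality, the pairs of such words satisfy
$$
\sum_{\pi(h)=\pi(h')}w(h)w(h')\ge e^{-CR}.
$$
Let $E$ consist of the corresponding words $hsh'^{-1}$, with $s\in\{s_5^{\pm1},s_6^{\pm1}\}$ again chosen to prevent cancellation.
\end{proof}

\section{Free products}\label{sec:products}

\begin{definition}
Let $\Theta\subset\Delta$. A flag $x$ is a \emph{$\Theta$-pole} of a subgroup $H<\G$ if there is $c>0$ such that
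$$
|f_\alpha(x)(\Phi_\alpha(h)v_\alpha(x))|\ge c\norm{\Phi_\alpha(h)}\quad\text{for all }\alpha\in\Theta\text{ and }h\in H\smallsetminus\{e\}.
$$
\end{definition}

The set of $\Theta$-poles is open. We do not require $H$ to be $\Ps_\Theta$-Anosov.

\begin{proposition}\label{prop:product}
Let $\theta\subset\Theta\subset\Delta$, and let $H_1,\dots,H_q<\G$ be $\Ps_\theta$-Anosov groups, each with a $\Theta$-pole. Let $v=\opp v\in\interior\fa^+$ and $b\ge0$. Let $\mathcal T\subset\fa_\Theta^*$ be a finite set of forms, positive at $v$, such that
$$
\sum_{h\in H_i}e^{-\phi\kappa(h)+b|h|^{1/3}}<\infty\quad\text{for all }i\text{ and all }\phi\in\mathcal T.
$$
Then there is a $\Ps_\theta$-Anosov group $\Ga=\Ga_0*\Ga_1*\dots*\Ga_q$ with the following properties.
\begin{enumerate}
\item $\Ga_0$ is free and Zariski dense, and $\Ga_i$ is conjugate to $H_i$ for $i\ge1$.
\item $v\in\interior\Lc(\Ga)$.
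\item $\sum_{\ga\in\Ga}e^{-\phi\kappa(\ga)+b|\ga|^{1/3}}<\infty$ for all $\phi\in\mathcal T$.
\end{enumerate}
If $\G=\SL(d,\R)$ and every $H_i$ lies in $\SL(d,\Z)$, then $\Ga$ can be taken in $\SL(d,\Z)$.
\end{proposition}

\begin{proof}
\emph{Choice of generators.} Let $\mathcal C\ni v$ be an $\opp$-invariant open cone on which all forms in $\mathcal T$ are positive. Choose loxodromic elements $g_1,\dots,g_q$ and $z_j=\exp X_j$, with each $X_j$ conjugate into $\fa$, such that:
\begin{itemize}
\item all their Jordan projections lie in $\mathcal C$, and $v$ is interior to the cone spanned by the $\lambda(z_j)$;
\item $g_i^-$ is a $\Theta$-pole of $H_i$;
\item the flags in the finite list $Y=\{g_i^+,z_j^\pm\}$ are pairwise transverse;
\item the $X_j$ span the Lie algebra of $\G$.
\end{itemize}
To do this, choose the $g_i$ first. Then take at least $\dim\G$ elements $z_j$ with suitable Jordan projections, and conjugate them one at a time. Making $z_j^\pm$ transverse to the earlier flags is a non-empty Zariski open condition on the conjugating element. So is moving $X_j$ out of a given proper subspace. The group $\SL(d,\Z)$ is Zariski dense, and it contains loxodromic elements with fixed flags in any given open sets and Jordan projection in any given open subcone of $\fa^+$ \cite[\S\S3.6, 4]{Ben}. After squaring, their eigenvalues are positive. So the choices can also be made in $\SL(d,\Z)$.

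For a large integer $r$, let $\Ga_i=g_i^rH_ig_i^{-r}$, let $\Ga_0$ be generated by the $z_j^r$, and let $\Ga$ be generated by all of these. The Zariski closure of $\Ga_0$ contains each $\exp(\R X_j)$, so $\Ga_0$ is Zariski dense. Part (2) follows from convexity of the limit cone.

\emph{Ping-pong.} A \emph{syllable} is a non-trivial element of one of the factors $\Ga_i$ ($i\ge1$) or $\langle z_j^r\rangle$. For $s=g_i^rhg_i^{-r}$, set
$$
y^+(s)=y^-(s)=g_i^+,\qquad\hat\kappa(s)=\kappa(h)+r\lambda(g_i)+r\lambda(g_i^{-1}).
$$
For $s\in\langle z_j^r\rangle$, set $y^\pm(s)=s^\pm$ and $\hat\kappa(s)=\lambda(s)$. By \eqref{eq:lox}, as $r\to\infty$,
\begin{multline*}
\frac{\Phi_\alpha(g_i^rhg_i^{-r})}{\norm{\Phi_\alpha(g_i^r)}\norm{\Phi_\alpha(h)}\norm{\Phi_\alpha(g_i^{-r})}}\\
=\pm\frac{f_\alpha(g_i^-)(\Phi_\alpha(h)v_\alpha(g_i^-))}{\norm{\Phi_\alpha(h)}}\,v_\alpha(g_i^+)\otimes f_\alpha(g_i^+)+o(1)
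\end{multline*}
uniformly in $h$. For $\alpha\in\Theta$ and $h\ne e$, the scalar on the right is bounded away from zero. Thus for $\alpha\in\Theta$, uniformly over all syllables,
$$
\frac{\Phi_\alpha(s)}{\norm{\Phi_\alpha(s)}}=\pm v_\alpha(y^+(s))\otimes f_\alpha(y^-(s))+o(1),\qquad\omega_\alpha\kappa(s)\ge\omega_\alpha\hat\kappa(s)-C.
$$
Here and in the rest of the proof, $C$ does not depend on $r$.

Fix a small $\epsilon$ with $\angle(y,y')\ge4\epsilon$ for distinct $y,y'\in Y$. Let $\Nc(y)$ be the closed set of flags $x$ such that $v_\alpha(x)$ is within $\epsilon$ of $\pm v_\alpha(y)$ for all $\alpha\in\Theta$. Suppose $r$ is large, $y\ne y^-(s)$ and $x\in\Nc(y)$. Then $sx\in\Nc(y^+(s))$, and $\norm{\Phi_\alpha(s)v_\alpha(x)}\ge\epsilon\norm{\Phi_\alpha(s)}$ for $\alpha\in\Theta$.

Let $\ga=\ga_1\cdots\ga_n$ be a product of syllables, with consecutive ones in different factors. Let $x\in\Nc(y)$ with $y\neq y^-(\ga_n)$. Iterating the last estimate, we get for $\alpha\in\Theta$
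\begin{equation}\label{eq:pingpong}
\sum_l\omega_\alpha\hat\kappa(\ga_l)-Cn\le\omega_\alpha B(\ga,x)\le\omega_\alpha\kappa(\ga)\le\sum_l\omega_\alpha\hat\kappa(\ga_l)+Cn.
\end{equation}
The last inequality holds for every $\alpha\in\Delta$, by submultiplicativity.

\emph{Conclusion.} A simple root $\alpha$ is a positive multiple of $\omega_\alpha$ minus a non-negative combination of the other fundamental weights. So for $\alpha\in\theta$ and $r$ large,
$$
\alpha\kappa(\ga)\ge\sum_l(\alpha\hat\kappa(\ga_l)-C)\ge c\sum_l|\ga_l|.
$$
Hence $\Ga$ is the free product of the factors, and it is $\Ps_\theta$-Anosov. By \eqref{eq:pingpong}, the series in (3) is at most $\sum_{n\ge0}Z^n$, where
$$
Z=\sum_{\text{syllables }s}e^{-\phi\hat\kappa(s)+b|s|^{1/3}+C}.
$$
Since $\phi>0$ on $\mathcal C$, we have $Z\to0$ as $r\to\infty$.
\end{proof}

\begin{proposition}\label{prop:measures}
In Proposition~\ref{prop:product}, suppose that $\Theta=\Delta$ and $q=2$. Let $\phi\in\mathcal T$, and suppose that $\sum_{h\in H_i}e^{-\phi\kappa(h)+t|h|}=\infty$ for $i=1,2$ and all $t>0$. Then $\Lambda(\Ga)$ carries mutually singular $\phi$-PS-measures $\nu_1,\nu_2$, and $\Ga$ is not ergodic on $(\Fc^{(2)},\nu_1\otimes\nu_1)$.
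\end{proposition}

\begin{proof}
The formula $\ga\cdot\nu=\ga_*(e^{-\phi B(\ga,\cdot)}\nu)$ defines an action on measures, whose fixed probability measures are the $\phi$-PS-measures. Let $x=z_1^+\in\Lambda(\Ga)$. By \eqref{eq:pingpong}, $B(s,x)=\kappa(s)+O(1)$ for $s\in\Ga_i$.

Following Patterson, choose a non-decreasing function $\vartheta$ with $\vartheta(n+1)/\vartheta(n)\to1$ and $\sum_{s\in\Ga_i}\vartheta(|s|)e^{-\phi\kappa(s)}=\infty$. Let $\nu_i^0$ be a weak limit, as $t\searrow0$, of the normalizations of
$$
\sum_{s\in\Ga_i}\vartheta(|s|)e^{-t|s|}\,s\cdot\delta_x.
$$
Then $\nu_i^0$ is fixed by $\Ga_i$ and is supported on the accumulation points of $\Ga_ix$. These lie in $\Lambda(\Ga)\cap\Nc(g_i^+)$. Since $B(s,x)=\kappa(s)+O(1)$, they also lie in the preimage $E_i\subset\Fc$ of $\xi(\partial\Ga_i)$.

Put $\nu_i=\sum_{\ga\in\Ga/\Ga_i}\ga\cdot\nu_i^0$. Using coset representatives whose last syllable is not in $\Ga_i$, we see from \eqref{eq:pingpong} that the total mass is at most $\sum Z^n<\infty$. After normalization, $\nu_i$ is a $\phi$-PS-measure carried by $\Ga E_i$.

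In the boundary of the free product, the sets $\ga\partial\Ga_i$, for $i=1,2$ and $\ga\in\Ga/\Ga_i$, are pairwise disjoint. So $\nu_1\perp\nu_2$. For the same reason, the $\Ga$-orbits of $E_1\times z_1^rE_1$ and $E_1\times z_1^{2r}E_1$ are disjoint. Each meets $\Nc(g_1^+)\times\Nc(z_1^+)$ in a set of positive $\nu_1\otimes\nu_1$-measure, and this product lies in $\Fc^{(2)}$ because $\epsilon$ is small.
\end{proof}

\section{The examples in $\SL(d,\Z)$}\label{sec:examples}

We prove Theorems~\ref{thm:count} and~\ref{thm:regular} together, using cases (S) and (Z) respectively.

\subsection{Two Anosov free groups}\label{sec:blocks}
Fix conjugate hyperbolic elements $t_1,\dots,t_6\in\SL(2,\Z)$ with twelve distinct fixed points, and let $e^\varsigma$ be their spectral radius. Define $\tau_r:F\to\SL(2,\Z)$ by $\tau_r(s_j)=t_j^r$. For $r$ large this is a Schottky representation, so $\ell_r(h)=\log\norm{\tau_r(h)}$ is admissible. Let $c_r(h)$ be the lower left entry of $\tau_r(h)$. The fixed points are irrational, so they differ from $\R e_1$. Ping-pong in $\R^2$ then gives, for $h\neq e$,
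\begin{equation}\label{eq:schottky}
\big|\ell_r(h)-r\varsigma|h|\big|\le C|h|,\qquad|c_r(h)|\ge c\norm{\tau_r(h)},
\end{equation}
with constants independent of $r$.

In case (S), let $\sigma(h)X=\pi(h)X\pi(h)^t$ on the six-dimensional space of symmetric $3\times3$ matrices. Use an orthonormal basis for the trace form that begins with $\mathrm{Id}/\sqrt3$. In case (Z), let $\sigma^{(j)}(h)=A^{\pi_j(h)}$ for $j=1,2,3$. Each of these representations has determinant one and preserves a lattice. Moreover,
\begin{equation}\label{eq:corner}
\text{its upper left entry is comparable to its norm, uniformly in }h.
\end{equation}
Indeed, in case (S) this entry is $\frac13\operatorname{tr}(\pi(h)\pi(h)^t)$. In case (Z) it is a fixed positive combination of the two eigenvalues.

Let $n=\lfloor d/2\rfloor$, and write $\mathbf 1_l$ for the trivial representation of dimension $l$. For $i=1,2$, consider the following ordered list $(\sigma_{ij})_j$ of \emph{blocks}, followed by enough copies of $\mathbf 1_1$ to make the total dimension $n$.
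$$
\begin{array}{c|c|c}
&i=1&i=2\\\hline
\text{(S)}&\mathbf 1_1,\ \sigma,\ \mathbf 1_1,\ \mathbf 1_5&\mathbf 1_1,\ \mathbf 1_1,\ \mathbf 1_5,\ \sigma\\
\text{(Z)}&\mathbf 1_1,\ \sigma^{(1)},\ \sigma^{(2)},\ \sigma^{(3)},\ \mathbf 1_1&\mathbf 1_1,\ \mathbf 1_1,\ \sigma^{(1)},\ \sigma^{(2)},\ \sigma^{(3)}
\end{array}
$$
Each list divides $\{1,\dots,n\}$ into consecutive intervals. Choose integers $a_{i1}>a_{i2}>\dots>0$. Let $v_i\in\fa^+$ have entries $\pm a_{ij}$, each repeated $\dim\sigma_{ij}$ times, and a middle entry $0$ if $d$ is odd. The vectors $v_1,v_2$ are not parallel. After multiplying them by integers to make their norms nearly equal, we have
\begin{equation}\label{eq:acute}
\langle v_1,v_2\rangle<\min(\norm{v_1}^2,\norm{v_2}^2).
\end{equation}

Let $\Theta=\{\alpha_p:\alpha_p(v_1+v_2)>0\}$, a symmetric set. For $p\le n$, the root $\alpha_p$ lies in $\Theta$ exactly when $p$ ends a block in one of the two lists. In case (Z) this gives $\Theta=\Delta$. In case (S) these indices are $1,2,7,8$ and $13,\dots,n$, while $\sigma$ occupies positions $2,\dots,7$ in the first list and $8,\dots,13$ in the second. So in both cases
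\begin{equation}\label{eq:firstlast}
\Theta\text{ meets each non-trivial block in exactly its first and last index.}
\end{equation}

For a large integer $L$, define
$$
\varrho_i=\bigoplus_j\tau_{La_{ij}}\otimes\sigma_{ij}:F\to\SL(d,\R),
$$
adding a trivial line if $d$ is odd. Let $\kappa_i(h)$ be the Cartan projection obtained when every $\sigma_{ij}$ is replaced by the trivial representation of the same dimension. Then $\kappa_i$ is admissible, and by \eqref{eq:schottky}
\begin{equation}\label{eq:ray}
\norm{\kappa_i(h)-L\varsigma|h|v_i}\le C|h|,\quad\text{with $C$ independent of }L.
\end{equation}

\begin{lemma}\label{lem:blocks}
For $L$ large, $\varrho_i$ is faithful and $\Ps_1$-Anosov, and $\varrho_i(F)$ has a $\Theta$-pole. The difference $\omega_p\kappa(\varrho_i(h))-\omega_p\kappa_i(h)$ is always non-negative. It vanishes if $h\in\ker\pi$ or $p\in\{1,d-1\}$, and it equals $\log\norm{\sigma_{ij}(h)}$ if $p$ is the first index of the block $\sigma_{ij}$.
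\end{lemma}

\begin{proof}
The logarithms of the singular values of $\sigma_{ij}(h)$ are $O(|h|)$. By \eqref{eq:schottky}, for $L$ large the $n$ largest singular values of $\varrho_i(h)$ are therefore ordered block by block, with logarithmic gaps of at least $|h|$ between blocks. The first block is a line, so $\varrho_i$ is faithful and $\Ps_1$-Anosov. If $p\le n$ is the $p'$-th index of the block $\sigma_{ij}$, then
\begin{equation}\label{eq:omega}
\omega_p\kappa(\varrho_i(h))=\omega_p\kappa_i(h)+\log\norm{\wedge^{p'}\sigma_{ij}(h)}.
\end{equation}
Together with $\omega_{d-p}\kappa(g)=\omega_p\kappa(g^{-1})$, this proves the assertions about the difference.

Let $b_1,\dots,b_n$ be the concatenated bases of the blocks. Let $x$ be the flag of the ordered basis $e_1\otimes b_1,\dots,e_1\otimes b_n,e_2\otimes b_n,\dots,e_2\otimes b_1$, with the trivial line in the middle if $d$ is odd. For $p\le n$, the number $f_p(x)(\wedge^p\varrho_i(h)v_p(x))$ is, up to sign, the leading principal $p\times p$ minor of
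$$
\bigoplus_jc_{La_{ij}}(h)\,\sigma_{ij}(h).
$$
By \eqref{eq:schottky}, for $h\ne e$ its absolute value is comparable to $e^{\omega_p\kappa_i(h)}$ times that of the leading $p'\times p'$ minor of $\sigma_{ij}(h)$. If $\alpha_p\in\Theta$, the latter is comparable to $\norm{\wedge^{p'}\sigma_{ij}(h)}$, by \eqref{eq:corner} and \eqref{eq:firstlast}. Now \eqref{eq:omega} gives the pole inequality for $p\le n$. The inequality for $(d-p,h)$ is the same as the one for $(p,h^{-1})$.
\end{proof}

Each $\varrho_i(F)$ preserves a lattice, so it is conjugate to a subgroup $H_i<\SL(d,\Z)$. Conjugation preserves the existence of a pole and changes $\kappa$ by a bounded amount.

\subsection{Choice of the linear form}
Let $P_i$ be the pressure function of $\kappa_i$. Let $\phi$ be the point of least norm in the closed convex set $\{P_1\le0,\ P_2\le0\}\subset\fa^*$, and let $-m_i$ be the gradient of $P_i$ at $\phi$. Write $\phi=\delta\langle u,\cdot\rangle$ with $\norm u=1$.

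\begin{lemma}\label{lem:form}
For $L$ large, $P_1(\phi)=P_2(\phi)=0$ and $\delta u=\beta_1m_1+\beta_2m_2$ with $\beta_1,\beta_2>0$. The coefficient of $\omega_p$ in $\phi$ is positive if $\alpha_p\in\Theta$ and zero otherwise.
\end{lemma}

\begin{proof}
The two constraints can be satisfied strictly. So the Lagrange multiplier rule gives $\delta u=\beta_1m_1+\beta_2m_2$ with $\beta_i\ge0$ and $\beta_iP_i(\phi)=0$.

By \eqref{eq:ray}, as $L\to\infty$ we have $m_i/L\to\varsigma v_i$, and $P_i(\eta/L)\to\log11-\varsigma\eta(v_i)$ locally uniformly in $\eta\in\fa^*$. Hence $L\phi$ converges to the form $\eta$ of least norm with $\varsigma\eta(v_i)\ge\log11$ for $i=1,2$. By \eqref{eq:acute}, this form is dual to a combination of $v_1$ and $v_2$ with both coefficients positive. So $\beta_1,\beta_2>0$ for $L$ large.

Finally, $\alpha_p(m_i)$ is zero when $\alpha_p(v_i)=0$ and is positive otherwise. The coefficient of $\omega_p$ in $\phi$ is $\alpha_p(\delta u)$.
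\end{proof}

Fix such an $L$, and let $w_i=e^{-\phi\kappa_i}$. By Lemmas~\ref{lem:blocks} and~\ref{lem:form} and by \eqref{eq:firstlast}, there is $t>0$ with
$$
e^{-\phi\kappa(\varrho_i(h))}\le w_i(h)\prod_j\norm{\sigma_{ij}(h)}^{-t}.
$$
Lemma~\ref{lem:upper} now gives the summability hypothesis of Proposition~\ref{prop:product} for $\phi$, with some $b>0$ in case (S) and with $b=0$ in case (Z). The form $\eta=\omega_1-\omega_{d-1}$ vanishes on $\kappa(\varrho_i(F))$ and at $u$, so the hypothesis also holds for $\phi+\eta$.

Apply Proposition~\ref{prop:product} to $H_1,H_2$ with $\theta=\{\alpha_1,\alpha_{d-1}\}$. In case (S), take $\mathcal T=\{\phi\}$ and any $v=\opp v\in\interior\fa^+$. In case (Z), take $\mathcal T=\{\phi,\phi+\eta\}$ and $v=u$. We obtain a Zariski dense, free, $\Ps_1$-Anosov group $\Ga<\SL(d,\Z)$ with $\psi_\Ga\le\phi$.

\begin{lemma}\label{lem:sector}
We have $\psi_\Ga=\phi$ on $\R_+m_1+\R_+m_2$. Consequently $\delta(\Ga)=\delta$ and $u_\Ga=u$.
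\end{lemma}

\begin{proof}
Lemma~\ref{lem:lower} with $M=R$ gives at least $e^{2R^3\phi(m_i)-CR^2}$ elements of $\Ga_i$ with Cartan projection $2R^3m_i+O(R^2)$. So $\psi_\Ga(m_i)\ge\phi(m_i)$, and the first claim follows from concavity. The sector contains $u$, which is the unique maximizer of $\phi$ on the unit sphere.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:regular}}
We are in case (Z). Proposition~\ref{prop:product} gives $u\in\interior\Lc(\Ga)$ and part (1). Both $\phi$ and $\phi+\eta$ are tangent at $u$, so $\psi_\Ga$ is not differentiable there. With Lemma~\ref{lem:sector}, this proves (2). Lemma~\ref{lem:lower} with $M=R$ gives sets in $\ker\pi$ of weight at least $e^{-CR}$, made of words of length at least $cR^3$. Hence Proposition~\ref{prop:measures} applies and gives (3).\qed

\subsection{Proof of Theorem~\ref{thm:count}}
We are in case (S). Since $\alpha_3\notin\Theta$, we have $\alpha_3(u_\Ga)=0$. We also have $\phi\kappa(\ga)\le\delta\norm{\kappa(\ga)}$ and $\norm{\kappa(\ga)}\le C|\ga|$. So Proposition~\ref{prop:product}(3) gives
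$$
\sum_{\ga\in\Ga}\exp\big(-\delta\norm{\kappa(\ga)}+c\norm{\kappa(\ga)}^{1/3}\big)<\infty,
$$
which implies the upper bound. For the lower bound, call $\ga_1\ga_2$ a \emph{pair} if $\ga_i\in\Ga_i\smallsetminus\{e\}$ for $i=1,2$.

\medskip\noindent\textbf{Claim:} For each large $T$ there is $T'\in[T-CT^{2/3},T]$ such that at least $e^{\delta T'-CT^{1/3}}$ pairs $\ga$ satisfy $\norm{\kappa(\ga)}\le T'$.

\medskip\noindent\emph{Proof of Claim:}
It suffices to find such a $T'$ with $|T'-T|\le CT^{2/3}$, since we may first decrease $T$ by a multiple of $T^{2/3}$. Apply Lemma~\ref{lem:lower} to $\kappa_i$ with $R=\lceil T^{1/3}\rceil$ and $M=\lceil\beta_iT/(2\delta R^2)\rceil$, obtaining sets $E_i$. For $(h_1,h_2)\in E_1\times E_2$, put $y=\kappa_1(h_1)+\kappa_2(h_2)$. Then
$$
y=Tu+O(R^2),\qquad\sum_{E_1\times E_2}e^{-\delta\langle u,y\rangle}\ge e^{-CR}.
$$
By the pigeonhole principle, there is an integer $T_1=T+O(R^2)$ such that $\langle u,y\rangle\in[T_1,T_1+1)$ for at least $e^{\delta T_1-CR}$ choices of $(h_1,h_2)$. For these choices, Pythagoras' theorem gives
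$$
\norm y\le T_1+1+O(R^4/T)\le T_1+CR.
$$
Let $\ga_i\in\Ga_i$ correspond to $h_i$, so that $\kappa(\ga_i)=\kappa_i(h_i)+O(1)$. Put $H=\kappa(\ga_1\ga_2)$. Each $\omega_p\kappa$ is subadditive, so
$$
\norm H^2=\sum_p\alpha_p(H)\omega_p(H)\le\langle H,\kappa(\ga_1)+\kappa(\ga_2)\rangle.
$$
Thus $\norm H\le\norm y+C$, and we can take $T'=T_1+CR$.\hfill$\blacktriangleleft$

\medskip
Apply the claim to $T$, then to $T-T'$, and so on until the remainder is bounded. Multiply together one pair from each stage. The products are distinct, by uniqueness of normal forms, and they move $o$ by at most $T$. The successive remainders decrease at least geometrically, so their cube roots sum to $O(T^{1/3})$. Hence $N_\Ga(T)\ge e^{\delta T-CT^{1/3}}$.\qed

\section{A jump of the critical exponent}\label{sec:jump}

We prove Theorem~\ref{thm:jump}, using the classical observation that the conjugates of one element in a free group grow at half the full rate.

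Let $F_3=\langle s_1,s_2,s_3\rangle$. Write $|h|=|h|'+|h|''$, where $|h|''$ counts the letters $s_3^{\pm1}$. Let $g\in\SL(2,\R)$ be a fixed large power of a unipotent element whose fixed point differs from $\R e_1$ and from those of $t_1,t_2$. For large integers $L$ and $M\ge10L$, define $\tau,\tau':F_3\to\SL(2,\R)$ by
$$
\tau:(s_1,s_2,s_3)\mapsto(t_1^{10L},t_2^{10L},t_3^M),\qquad\tau':(s_1,s_2,s_3)\mapsto(t_1^{9L},t_2^{9L},g).
$$
Ping-pong, with each power of $g$ treated as one syllable, gives
\begin{gather*}
\log\norm{\tau(h)}\ge(10L\varsigma-C)|h|'+(M\varsigma-C)|h|'',\\
(9L\varsigma-C)|h|'\le\log\norm{\tau'(h)}\le(9L\varsigma+C)|h|'+C|h|'',
\end{gather*}
with $C$ independent of $L$ and $M$. It also shows that the lower left entries of $\tau(h)$ and $\tau'(h)$ are comparable to their norms for $h\ne e$.

Let $n=\lfloor d/2\rfloor\ge5$ and $\varrho=\tau\oplus(\tau')^{\oplus(n-1)}$, adding a trivial line if $d$ is odd. As in Lemma~\ref{lem:blocks}, $\varrho$ is $\Ps_1$-Anosov and $\varrho(F_3)$ has a $\Delta$-pole. Let $v_0\in\fa^+$ have entries $\pm10$ once and $\pm9$ repeated $n-1$ times, with a middle $0$ if $d$ is odd. Then $\norm{v_0}^2\ge848>800$, so we can fix $\beta$ with
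$$
\log3<\beta<\frac{\norm{v_0}}{20\sqrt2}\log3.
$$
Put $\phi=\beta\langle v_0,\cdot\rangle/(L\varsigma\norm{v_0}^2)$. For $L$ large we have $\phi\kappa(\varrho(h))\ge\beta'|h|'+\beta''|h|''$, where $\beta'>\log3$ and $\beta''\to\infty$ as $M\to\infty$. So $\sum_he^{-\phi\kappa(\varrho(h))}<\infty$ once $M$ is large. Proposition~\ref{prop:product} yields a $\Ps_1$-Anosov group $\Ga=\Ga_0*\Ga_1$ with
$$
\delta(\Ga)\le\norm\phi=\frac{\beta}{L\varsigma\norm{v_0}}.
$$

Let $\rho$ be the inclusion of $\Ga$. Choose elliptic elements $g_k\to g$ with $g_k^k=e$, and obtain $\rho_k$ from $\rho$ by replacing $g$ with $g_k$. For large $k$, the representation $\rho_k$ is $\Ps_1$-Anosov. It is Zariski dense because its image contains $\Ga_0$. For $h\in\langle s_1,s_2\rangle$, the elements $hs_3^kh^{-1}$ have distinct images under $\tau$ and are trivial in all the other summands. Their images under $\rho_k$ therefore move $o$ by at most $2\sqrt2(10L\varsigma+C)|h|+C_k$. Hence
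$$
\delta(\rho_k(\Ga))\ge\frac{\log3}{2\sqrt2(10L\varsigma+C)}.
$$
This bound does not depend on $k$, and it exceeds $\beta/(L\varsigma\norm{v_0})$ if $L$ was chosen large.\qed

\part{Groups with few missing roots}

\section{One missing root}\label{sec:one}

In this section $\Ga$, $\theta$ and $v$ are as in Theorem~\ref{thm:one}, and $\Delta\smallsetminus\theta=\{\alpha\}$. Let $\mathcal T$ be the set of forms tangent at $v$. It is non-empty and convex, and each of its elements has a PS-measure on $\Lambda(\Ga)$. Write $p_\phi(\ga)=e^{-\phi\kappa(\ga)}$ and $p_\phi(E)=\sum_{\ga\in E}p_\phi(\ga)$.

\subsection{Shadows}
Following \cite{KZ2}, put
$$
\Oc_R(g)=g\{x\in\Fc:\omega_\beta B(g,x)>\omega_\beta\kappa(g)-R\text{ for all }\beta\in\Delta\}.
$$
Call a sequence $(g_n)$ \emph{regular} if $\min_{\beta\in\Delta}\beta\kappa(g_n)\to\infty$. The \emph{contracting conical limit set} consists of the flags that lie in $\bigcap_n\Oc_R(\ga_n)$ for some $R$ and some regular sequence in $\Ga$. It is $\Ga$-invariant. Let $\omega=\sum_{\beta\in\theta}(\omega_\beta+\omega_\beta\circ\opp)$. We use the following results from \cite[Lemmas 5.4--5.6, Theorems 6.1 and 6.2]{KZ2}, recalled in \cite[\S\S2, 4]{KZ}.
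\begin{itemize}
\item[(O1)] If $\nu$ is a $\phi$-PS-measure and $R$ is large, then $\nu(\Oc_R(\ga))\asymp p_\phi(\ga)$.
\item[(O2)] Along a regular sequence, $U(g_n)\in\Oc_R(g_n)$ and $\operatorname{diam}\Oc_R(g_n)\to0$.
\item[(O3)] If $\ga,\ga'\in\Ga$ and $\Oc_R(\ga)\cap\Oc_R(\ga')\ne\emptyset$, then
$$\omega\kappa(\ga^{-1}\ga')\le|\omega\kappa(\ga)-\omega\kappa(\ga')|+C(R).$$
\end{itemize}
Let $S_n=\{\ga\in\Ga:n\le\omega\kappa(\ga)<n+1\}$, a finite set invariant under inversion. By (O3), the shadows $\{\Oc_R(\ga)\}_{\ga\in S_n}$ have overlap bounded independently of $n$. By (O1), $\sup_np_\phi(S_n)<\infty$ for $\phi\in\mathcal T$.

\subsection{Cutting regular elements}

\begin{lemma}\label{lem:cuts}
For each $\epsilon>0$ there are $c,C>0$ with the following property. Let $e=\ga_0,\dots,\ga_n=\ga$ be a word geodesic with $n$ large and $\alpha\kappa(\ga)\ge\epsilon n$. Then there are indices $i_1<\dots<i_m$, with $m=\lfloor cn\rfloor$, such that:
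\begin{enumerate}
\item $\alpha\kappa(\ga_{i_a}^{-1}\ga_{i_b})\ge c(b-a)-C$ for $a<b$;
\item if cutting at $k\ge1$ of these indices gives $\ga=\eta_0\cdots\eta_k$, then $\norm{\kappa(\ga)-\sum_l\kappa(\eta_l)}\le Ck$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathsf L$ be the Levi subgroup stabilizing the standard transverse pair in $(\G/\Ps_\theta)^2$. Its symmetric space is $\fa_\theta\times Z$, where $Z$ has rank one. Scale the metric on $Z$ so that $e^H$ moves its base point $o_Z$ by $|\alpha(H)|$.

The points $\ga_i$ lie, in order, uniformly close to a geodesic from some $\zeta^-\in\partial\Ga$ to some $\zeta^+\in\partial\Ga$. So the pairs $\ga_i^{-1}(\xi(\zeta^+),\xi(\zeta^-))$ stay in a fixed compact subset of $\G/\mathsf L$. We can therefore write $\ga_i=gl_ib_i$, where $g$ maps the standard pair to $(\xi(\zeta^+),\xi(\zeta^-))$, $l_i\in\mathsf L$, and the $b_i$ are uniformly bounded. For $i<j$, write $l_i^{-1}l_j=ke^Hk'$ with $k,k'\in\mathsf K\cap\mathsf L$ and $\alpha(H)\ge0$. Then $H=w\kappa(l_i^{-1}l_j)$ for some $w$ in the Weyl group.

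If $j-i$ is large, then $U_\theta(\ga_i^{-1}\ga_j)$ is uniformly close to $\ga_i^{-1}\xi(\zeta^+)=b_i^{-1}\Ps_\theta$. Hence $kw\Ps_\theta=U_\theta(l_i^{-1}l_j)$ is close to $\Ps_\theta$. The isometry $k$ fixes $\Ps_\theta$ and the Weyl group is finite, so $w\Ps_\theta=\Ps_\theta$. Thus $w$ is trivial or is the reflection in $\alpha$. Since $\alpha(H)\ge0$, we get $H=\kappa(l_i^{-1}l_j)$. Consequently, for all $i<j$:
\begin{itemize}
\item the $\fa_\theta$-component of $\kappa(\ga_i^{-1}\ga_j)$ is $y_j-y_i+O(1)$, where $y_i$ is the translation part of $l_i$ on $\fa_\theta$;
\item $\alpha\kappa(\ga_i^{-1}\ga_j)=d_Z(z_i,z_j)+O(1)$, where $z_i=l_io_Z$.
\end{itemize}

The path $(z_i)$ has steps of length at most a constant $K$. Let $r_i$ be the distance from $z_0$ to the projection of $z_i$ on the segment $[z_0,z_n]$, and let $\bar r_i=\max_{j\le i}r_j$. As $Z$ is negatively curved, there is $D=D(\epsilon,K)$ such that $|r_i-r_{i-1}|\le\epsilon/2$ whenever $z_i$ is at distance more than $D$ from the segment.

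Select the indices $i$ with $\bar r_i-\bar r_{i-1}>\epsilon/2$. Since $\bar r_n\ge\epsilon n-C$, there are at least $(\epsilon n/2-C)/K$ of them. At each selected index, $r_i=\bar r_i$ and $z_i$ is within $D$ of the segment. So $d_Z(z_i,z_j)=r_j-r_i+O(D)$ whenever $i<j$ are selected indices or endpoints. Moreover, $r_i$ increases by more than $\epsilon/2$ from one selected index to the next. Both assertions follow, because a vector of $\fa$ is determined linearly by its $\fa_\theta$-component and its value under $\alpha$.
\end{proof}

\begin{proposition}\label{prop:mass}
For each $\phi\in\mathcal T$ there are $c>0$ and sets $A_j\subset S_{n_j}$ such that
$$
p_\phi(A_j)\ge c\qquad\text{and}\qquad\min_{\ga\in A_j}\min_{\beta\in\Delta}\beta\kappa(\ga)\to\infty.
$$
\end{proposition}

\begin{proof}
Put $M(D)=\sup_np_\phi(\{\ga\in S_n:\alpha\kappa(\ga)\ge D\})$. The roots in $\theta$ tend to infinity with $|\ga|$, so it suffices to prove that $\inf_DM(D)>0$.

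Since $\alpha(v)>0$, there is $\epsilon>0$ such that $\alpha\kappa(\ga)\ge\epsilon|\ga|$ for all but finitely many $\ga$ whose Cartan projection lies in a narrow cone about $v$. Let $E_n=\{\ga:|\ga|=n,\ \alpha\kappa(\ga)\ge\epsilon n\}$. The numbers $p_\phi(E_n)$ do not decay exponentially, since otherwise the definition of the growth indicator would give $\psi_\Ga(v)<\phi(v)$.

Fix $D$, and apply Lemma~\ref{lem:cuts} to one geodesic for each $\ga\in E_n$. Choose $J=J(D)$ so that the bound in part (1) is at least $D$ when $b-a\ge J$. Put $k=\lfloor m/2J\rfloor$. There are at least $(m/2k)^k$ ways to choose $k$ of the $m$ cuts so that they are at least $J$ apart in the list. The resulting tuple $(\eta_0,\dots,\eta_k)$ determines both $\ga$ and the choice. Its $k-1$ middle entries satisfy $\alpha\kappa\ge D$. Also $\eta_l\in S_{q_l}$ with $\sum q_l\le Kn$, for an integer $K$ depending only on $\Ga$. By part (2),
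$$
\Big(\frac m{2k}\Big)^kp_\phi(E_n)\le C^k\binom{Kn+k+1}{k+1}M(D)^{k-1}.
$$
Hence $p_\phi(E_n)\le Cn\,(C_1M(D))^{k-1}$, with $C_1$ independent of $D$. For fixed $D$, the integer $k$ grows linearly in $n$. So $M(D)\ge1/C_1$.
\end{proof}

We record one consequence of (O1)--(O3). Let $A_j$ be such sets, and let $\nu$ be a PS-measure for any form $\phi'$. For continuous $f\ge0$,
\begin{equation}\label{eq:dominate}
\limsup_{j\to\infty}\sum_{\ga\in A_j}p_{\phi'}(\ga)f(U(\ga))\le C\int f\,d\nu.
\end{equation}
Indeed, each summand is at most $C\int_{\Oc_R(\ga)}(f+o(1))\,d\nu$, and the shadows have bounded overlap. The same estimate holds for the sets $A_j^{-1}$.

\subsection{Proof of Theorem~\ref{thm:one}}

\emph{Step 1: uniqueness.} Let $\nu_1,\nu_2$ be PS-measures for forms $\phi_1,\phi_2\in\mathcal T$. Take the sets $A_j$ given by Proposition~\ref{prop:mass} for $\phi=(\phi_1+\phi_2)/2$. By the Cauchy--Schwarz inequality,
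$$
c^2\le p_\phi(A_j)^2\le\sum_{A_j}\min(p_{\phi_1},p_{\phi_2})\cdot\sum_{A_j}\max(p_{\phi_1},p_{\phi_2}),
$$
and the last factor is bounded. So the measures $\sum_{\ga\in A_j}\min(p_{\phi_1},p_{\phi_2})(\ga)\,\delta_{U(\ga)}$ have a non-zero limit point. By \eqref{eq:dominate}, it is dominated by a multiple of each $\nu_i$. Thus $\nu_1$ and $\nu_2$ are not mutually singular.

Suppose $\phi_1=\phi_2$ and $\nu_1\ne\nu_2$. Then the normalized positive and negative parts of $\nu_1-\nu_2$ would be mutually singular PS-measures for this form. So each $\phi\in\mathcal T$ has a unique PS-measure $\nu_\phi$. It is ergodic, since its normalized restriction to an invariant set is again a PS-measure. Being ergodic and pairwise non-singular, the measures $\nu_\phi$, $\phi\in\mathcal T$, are all equivalent. The same conclusions hold at $\opp v$.

\smallskip
\emph{Step 2: divergence and conicality.} Fix $\phi\in\mathcal T$ and its sets $A_j$. These sets leave every finite set, so $\sum p_\phi=\infty$. By (O1) and bounded overlap, the sets $\bigcup_{\ga\in A_j}\Oc_R(\ga)$ have $\nu_\phi$-measure bounded below. Their limit superior has positive measure and lies in the contracting conical limit set. By ergodicity, that set has full measure.

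\smallskip
\emph{Step 3: double ergodicity.} We use a density argument in the spirit of Bader--Furman \cite{BF}. Write $\nu=\nu_\phi$ and $\bar\nu=\nu_{\phi\circ\opp}$, and note that $p_{\phi\circ\opp}(\ga^{-1})=p_\phi(\ga)$. Pass to a subsequence so that
$$
\Pi_j=\sum_{\ga\in A_j}p_\phi(\ga)\,\delta_{(U(\ga),U(\ga^{-1}))}
$$
converges to a measure $\Pi\ne0$. By \eqref{eq:dominate}, the marginals of $\Pi$ are at most $C\nu$ and $C\bar\nu$. Fix $R$ and let $W(a)=\{x:\angle(x,a)>e^{-R}\}$. For a bounded Borel function $f$ on $\Fc^2$, define
$$
D_f(a,b)=\int_{W(b)}\int_{W(a)}|f(a,y)-f(x,b)|\,d\bar\nu(y)\,d\nu(x).
$$

Suppose $f$ is $\Ga$-invariant, and let $f_0$ be continuous. Take $\ga\in A_j$, $(a,b)=(U(\ga),U(\ga^{-1}))$, $x\in W(b)$ and $y\in W(a)$. By \eqref{eq:angle}, $\ga x\in\Oc_R(\ga)$ and $\ga^{-1}y\in\Oc_R(\ga^{-1})$. Since $f(\ga x,y)=f(x,\ga^{-1}y)$, property (O2) gives
$$
|f_0(a,y)-f_0(x,b)|\le|f-f_0|(\ga x,y)+|f-f_0|(x,\ga^{-1}y)+o(1)
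$$
uniformly as $j\to\infty$. By \eqref{eq:angle}, the $\nu$-Jacobian of $\ga$ on $W(b)$ and the $\bar\nu$-Jacobian of $\ga^{-1}$ on $W(a)$ are both comparable to $p_\phi(\ga)$. Changing variables and using bounded overlap, we obtain
$$
\int D_{f_0}\,d\Pi_j\le C(R)\norm{f-f_0}_{L^1(\nu\otimes\bar\nu)}+o(1).
$$
The function $D_{f_0}$ is lower semicontinuous, so the bound passes to $\Pi$. The bounds on the marginals give $\int|D_f-D_{f_0}|\,d\Pi\le C\norm{f-f_0}_{L^1}$. Letting $f_0\to f$ in $L^1$, we conclude that $\int D_f\,d\Pi=0$ for every $R$.

The flags transverse to any given $b$ have positive $\nu$-measure, since $\Lambda(\Ga)$ is Zariski dense. So for $\Pi$-almost every $(a,b)$, the function $f(a,\cdot)$ is $\bar\nu$-almost everywhere constant on the flags transverse to $a$. The set of $a$ with this property is $\Ga$-invariant and has positive $\nu$-measure, and the constant is a $\Ga$-invariant function of $a$. By ergodicity of $\nu$, the function $f$ is almost everywhere constant on $\Fc^{(2)}$.

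\smallskip
\emph{Step 4: differentiability.} Let $\phi_1,\phi_2\in\mathcal T$ and $\eta=\phi_1-\phi_2$. Let $\mathcal G:\Fc^{(2)}\to\fa$ be the Gromov product. It is continuous, and the measures $e^{\phi_i\mathcal G}\,\nu_{\phi_i}\otimes\nu_{\phi_i\circ\opp}$ are $\Ga$-invariant \cite[\S9]{KZ}. By Steps 1 and 3 they are equivalent and ergodic, hence proportional. So $J=\log(d\nu_{\phi_1}/d\nu_{\phi_2})$ satisfies
$$
J(x)+\bar J(y)+\eta\mathcal G(x,y)=0\quad\text{almost everywhere on }\Fc^{(2)},
$$
for some measurable function $\bar J$. Given $x_0\in\Lambda(\Ga)$, Fubini's theorem provides a flag $y$ transverse to $x_0$ for which this holds for almost every $x$. Hence $J$ has a continuous version on $\Lambda(\Ga)$.

The identity $J(\ga x)=J(x)-\eta B(\ga,x)$ then holds everywhere on $\Lambda(\Ga)$. At the attracting flag of a loxodromic element $\ga$, it reads $\eta\lambda(\ga)=0$. These Jordan projections span $\fa$, so $\eta=0$. A concave function with a unique supergradient at an interior point is differentiable there.\qed

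\section{Two missing roots}\label{sec:two}

We prove Theorem~\ref{thm:two}. The Weyl chamber of $\SO_0(2,6)$ is $\{x_1\ge x_2\ge0\}$, and $\opp$ is trivial. As Tits representations we take the standard representation and its exterior square. The pairings $f_\alpha(y)(v_\alpha(x))$ are given by the invariant bilinear forms.

Let $\tau=\tau_r$ be as in Section~\ref{sec:blocks}, with $r$ large. Put $\ell=2\ell_r$, and let $\delta_0>0$ be the number for which the weights $e^{-\delta_0\ell}$ have pressure zero. Let $\sigma:F\to\SO_0(1,4)$ be the homomorphism $\pi$ of case (Z), followed by the embedding of $\Z^3$ as a lattice of parabolic translations. For a suitable vector $o'\in\R^{1,4}$ with $\langle o',o'\rangle=-1$, the displacement $D(h)$ of $o'$ satisfies
$$
\cosh D(h)=-\langle\sigma(h)o',o'\rangle=1+\tfrac12\norm{\pi(h)}^2.
$$
Give $\mathfrak{sl}_2(\R)$ the form $\frac12\operatorname{tr}(XY)$. The representations
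$$
\varrho=\operatorname{Ad}\tau\oplus\sigma,\qquad\varrho'=\operatorname{Sym}^4\tau\oplus\mathbf 1_3
$$
take values in $\SO_0(2,6)$. Their Cartan projections are $(\ell,D)$ and $(2\ell,\ell)$, so both are Anosov with respect to $x_1-x_2$.

Both have poles for all roots. For $\varrho'$, use the osculating flag at $\R e_1$. The two pairings are constant multiples of $c_r(h)^4$ and $c_r(h)^6$. For $\varrho$, let $X_+=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $X_0=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$, and use the isotropic flag with ordered basis $X_+,\,X_0+o'$. If $\tau(h)=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, the pairings of the images of these two vectors with the vectors themselves form the matrix
$$
\begin{pmatrix}-c^2/2&-ac\\cd&ad+bc-\cosh D(h)\end{pmatrix}.
$$
Its leading minors are $-c^2/2$ and $c^2(1+\cosh D(h))/2$. By \eqref{eq:schottky}, their absolute values are comparable to $e^{\ell(h)}$ and $e^{\ell(h)+D(h)}$, as required.

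Let $H_1,H_2<\G$ be the images of $(\varrho,\varrho')$ and $(\varrho',\varrho)$. Let $\theta=\{x_1-x_2,\ x_1'-x_2'\}$ and $v=(3,1;3,1)$. For $t\in\{2,3\}$, put
$$
\phi_t=\frac{\delta_0-t}3(x_1+x_1')+t(x_2+x_2').
$$
Then $\phi_t(v)=2\delta_0$, and $\phi_t\kappa=\delta_0\ell+tD$ on each $H_i$. Since $\sum_{q\in\Z^3}(1+\norm q^2)^{-t}<\infty$, Lemma~\ref{lem:upper} shows that the series $\sum_{H_i}e^{-\phi_t\kappa}$ converge. Proposition~\ref{prop:product} gives a Zariski dense $\Ps_\theta$-Anosov group $\Ga$ with $v\in\interior\Lc(\Ga)$ and $\sum_\Ga e^{-\phi_t\kappa}<\infty$ for both values of $t$.

By Lemma~\ref{lem:lower}, $\psi_\Ga\ge\delta_0$ at $(1,0;2,1)$ and at $(2,1;1,0)$. These vectors sum to $v$, so concavity gives $\psi_\Ga(v)\ge2\delta_0$. Thus $\phi_2$ and $\phi_3$ are distinct forms tangent at $v$, each with a convergent Poincar\'e series. Lemma~\ref{lem:lower} also verifies the hypothesis of Proposition~\ref{prop:measures}, so uniqueness and double ergodicity fail as well.\qed

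\begin{thebibliography}{BCLS}
\bibitem[AD]{AD} J. Aaronson and M. Denker, \emph{Local limit theorems for partial sums of stationary sequences generated by Gibbs--Markov maps}, Stoch. Dyn. 1 (2001).
\bibitem[Ale]{Alex} G. Alexopoulos, \emph{A lower estimate for central probabilities on polycyclic groups}, Canad. J. Math. 44 (1992).
\bibitem[BF]{BF} U. Bader and A. Furman, \emph{Some ergodic properties of metrics on hyperbolic groups}, preprint (2017).
\bibitem[Ben]{Ben} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997).
\bibitem[BPS]{BPS} J. Bochi, R. Potrie and A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).
\bibitem[BCLS]{BCLS} M. Bridgeman, R. Canary, F. Labourie and A. Sambarino, \emph{The pressure metric for Anosov representations}, Geom. Funct. Anal. 25 (2015).
\bibitem[CZZ]{CZZ} R. Canary, T. Zhang and A. Zimmer, \emph{Patterson--Sullivan measures for transverse subgroups}, J. Mod. Dyn. 20 (2024).
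\bibitem[Car]{Car} D. Cartwright, \emph{Some examples of random walks on free products of discrete groups}, Ann. Mat. Pura Appl. 151 (1988).
\bibitem[DOP]{DOP} F. Dal'bo, J.-P. Otal and M. Peign\'e, \emph{S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis}, Israel J. Math. 118 (2000).
\bibitem[DO]{DO} S. Dey and H. Oh, \emph{Deformations of Anosov subgroups: limit cones and growth indicators}, arXiv:2411.04020.
\bibitem[ELO1]{ELO1} S. Edwards, M. Lee and H. Oh, \emph{Anosov groups: local mixing, counting and equidistribution}, Geom. Topol. 27 (2023).
\bibitem[ELO2]{ELO2} S. Edwards, M. Lee and H. Oh, \emph{Cartan projections and the geometry of counting in higher rank}, arXiv:2611.20668.
\bibitem[GH]{GH} Y. Guivarc'h and J. Hardy, \emph{Th\'eor\`emes limites pour une classe de cha\^ines de Markov et applications aux diff\'eomorphismes d'Anosov}, Ann. Inst. H. Poincar\'e Probab. Statist. 24 (1988).
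\bibitem[KLP]{KLP} M. Kapovich, B. Leeb and J. Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings}, Geom. Topol. 22 (2018).
\bibitem[KOW]{KOW} D. M. Kim, H. Oh and Y. Wang, \emph{Properly discontinuous actions, growth indicators, and conformal measures for transverse subgroups}, arXiv:2306.06846.
\bibitem[KOZ]{KOZ} D. M. Kim, H. Oh and A. Zimmer, \emph{Strict concavity of the growth indicator function for relatively Anosov groups}, arXiv:2607.13760.
\bibitem[KZ1]{KZ} D. M. Kim and A. Zimmer, \emph{Measurable boundary maps and Patterson--Sullivan measures for non-Borel Anosov groups on the Furstenberg boundary}, arXiv:2603.28694.
\bibitem[KZ2]{KZ2} D. M. Kim and A. Zimmer, \emph{Vector-valued horofunction boundaries and Patterson--Sullivan measures}, arXiv:2603.28693.
\bibitem[LO]{LO} M. Lee and H. Oh, \emph{Dichotomy and measures on limit sets of Anosov groups}, Int. Math. Res. Not. (2024).
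\bibitem[MQ]{MQ} R. Mohammadpour and A. Quas, \emph{Non-unique equilibrium measures and freezing phase transitions for matrix cocycles for negative $t$}, arXiv:2507.01148.
\bibitem[PP]{PP} W. Parry and M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).
\bibitem[PS]{PS} R. Potrie and A. Sambarino, \emph{Eigenvalues and entropy of a Hitchin representation}, Invent. Math. 209 (2017).
\bibitem[Qui1]{Q1} J.-F. Quint, \emph{Divergence exponentielle des sous-groupes discrets en rang sup\'erieur}, Comment. Math. Helv. 77 (2002).
\bibitem[Qui2]{Q2} J.-F. Quint, \emph{Mesures de Patterson--Sullivan en rang sup\'erieur}, Geom. Funct. Anal. 12 (2002).
\bibitem[RW]{RW} E. Reyes and T. Wang, \emph{Regularity of Manhattan manifolds and exact dimensionality for relatively Anosov groups}, arXiv:2607.13730.
\bibitem[Rus]{Rush} T. Rush, \emph{On the superadditive pressure for 1-typical, one-step, matrix-cocycle potentials}, arXiv:2308.16694.
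\bibitem[Sam1]{Sam} A. Sambarino, \emph{The orbital counting problem for hyperconvex representations}, Ann. Inst. Fourier 65 (2015).
\bibitem[Sam2]{Sam2} A. Sambarino, \emph{A report on an ergodic dichotomy}, Ergodic Theory Dynam. Systems 44 (2024).
\end{thebibliography}

\end{document}
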